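\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\widetilde G}
\newcommand{\eps}{\varepsilon}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\hj}{\hat\jmath}

\begin{document}

\title{Existence of local product structures with any number of factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which splittings of the tangent bundle of a closed manifold, into any number of subbundles of rank at least two, can be deformed so as to become parallel for a torsion-free connection. This is possible if and only if each summand is the normal bundle of a Haefliger structure. For instance, $S^7$ has a torsion-free connection with three complementary parallel distributions. For summands of rank one, we show that the product of any closed stably parallelizable manifold with a circle carries a total foliation.
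\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

By de Rham's theorem, an orthogonal parallel splitting $TM=E_1\oplus\dots\oplus E_k$ on a complete simply connected Riemannian manifold comes from a product $M_1\times\dots\times M_k$. The local part of this statement only uses that the connection has no torsion. A splitting is parallel for some torsion-free connection exactly when it is a product in suitable charts, and it is then called a \emph{local product structure}. One would like to know what such a structure says about a closed manifold.

It says a great deal in the presence of further geometry. For Weyl connections one obtains the conformal products of Belgun and Moroianu \cite{BM}. Kourganoff \cite{Kou} split the universal cover when the Weyl connection is closed and not flat. Jiang \cite{J1} proved that a real-analytic conformal product on a compact simply connected manifold is a global product, after finding a smooth one on $S^3$ \cite{J2}. For holomorphic splittings of compact K\"ahler manifolds, see Beauville \cite{Bea} and the recent preprint \cite{OA}.

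Without further geometry, the question is the block-diagonal case of Calabi's problem on the existence of integrable $G$-structures, from Hirzebruch's list of 1954; see Kotschick's survey \cite{Kot}. Thurston \cite{Th1} reduced the existence of a single foliation of codimension at least two to homotopy theory. Meigniez \cite{Mei} showed that this foliation can be made complementary to a given one outside certain Reeb components. These components cannot in general be removed while the given foliation is kept fixed. Pairs of complementary foliations on four-manifolds of nonzero signature were constructed by Kotschick and Morita \cite{KM}. For three or more factors, the only general existence theorems on closed manifolds that we know of are in dimension three. They are due to Hardorp \cite{Ha} and to Asaoka, Dufraine and Noda \cite{ADN}, following examples of Tischler \cite{Ti}.

Our main result, Theorem~\ref{thm:main}, treats all dimensions and any number of factors: \emph{a splitting of the tangent bundle of a closed manifold into subbundles of rank at least two is homotopic to a local product structure if and only if each summand is the normal bundle of a Haefliger structure.} So there is no obstruction to making the $k$ foliations transverse to each other, beyond the obstructions to their separate existence. Summands of rank one are not covered. For them we prove a partial result, Theorem~\ref{thm:total}.

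Our concern is the case $k\geq3$, although the proof does not exclude $k=2$. Unlike de Rham's theorem, it does not follow from the case of two factors by induction. To make the leaves of $E_j$ cross a Reeb component, one has to give them holonomy. When $k\geq3$, this holonomy must preserve a product of at least two factors, so it can never have compact support. Cutting it off creates new singularities, which are larger than the one that was to be removed.

We deal with this in three steps. First, Meigniez's theorem and Bing's shrinking \cite{Bing} reduce the problem to singularities along very small tori. Second, we fill such a singularity with a variant of Thurston's Reeb component \cite{Th1}, using a holonomy which does not depend on the monodromy of the singularity. Tilting the other foliations across a Reeb component is an idea from the three-dimensional theory \cite{Ha,ADN}. Third, we build a finite system of singularities that supplies this holonomy to all of its own members. The covering argument in this step is modelled on Wilson's \cite{Wi}.

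Section~\ref{sec:prelim} contains the statements and the results we quote. The three steps occupy Sections~\ref{sec:reduction}, \ref{sec:filling} and~\ref{sec:system}. Section~\ref{sec:one} is about rank one.

\section{Preliminaries}\label{sec:prelim}

Everything is of class $C^\infty$. Fix $k\geq2$ and positive integers $p_1,\dots,p_k$ with sum $n$. Put $X_i=\R^{p_i}$ and $X=\prod X_i$, with projections $x_i$. For a product $W=\prod W_i$, we write $W_{\hj}$ for the product of the factors other than $W_j$.

A splitting $TM=\bigoplus E_i$ with $\operatorname{rk}E_i=p_i$ is determined by the distributions $H_i=\bigoplus_{j\neq i}E_j$, since $E_j=\bigcap_{i\neq j}H_i$.

\begin{definition}
The splitting is a \emph{local product structure} of type $(p_1,\dots,p_k)$ if all the $H_i$ are integrable. A local product structure of type $(1,\dots,1)$ is a \emph{total foliation}.
\end{definition}

Equivalently, the splitting is locally isomorphic to the \emph{standard} one on $X$, given by $H_i=\ker dx_i$. Gluing the flat connections of such charts by a partition of unity gives a torsion-free connection that preserves every $E_i$. Conversely, parallel distributions of a torsion-free connection are integrable.

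A \emph{Haefliger structure} with normal bundle $\nu$ is the germ, along the zero section of $\nu$, of a foliation complementary to the fibres. Every foliation defines a Haefliger structure with the same normal bundle.

\begin{theorem}\label{thm:main}
Let $M$ be a closed manifold and let $TM=E_1\oplus\dots\oplus E_k$ be a splitting with all ranks at least two. The following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The splitting is homotopic, through splittings, to a local product structure.
\item Each $H_i$ is separately homotopic to an integrable distribution.
\item Each $E_i$ is the normal bundle of a Haefliger structure.
\end{enumerate}
\end{theorem}

The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) are clear, and we shall prove (c)$\Rightarrow$(a).

\begin{corollary}
\begin{enumerate}[label=\textup{(\roman*)}]
\item A closed parallelizable manifold has local product structures of every type with all $p_i\geq2$. In particular, $S^7$ has one of type $(2,2,3)$ and $SU(3)$ has one of type $(2,2,2,2)$.
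\item On a closed six-manifold, a splitting into three oriented plane bundles with $e(E_i)^3=0$ for all $i$ is homotopic to a local product structure.
\end{enumerate}
\end{corollary}

\begin{proof}
Trivial bundles satisfy (c), which gives (i). The homotopy fibre of $\mathbb{CP}^2\to\mathbb{CP}^\infty$ is $S^5$, so $e(E_i)^3$ is the only obstruction to inducing $E_i$ from $\mathbb{CP}^2$. Every plane bundle over $\mathbb{CP}^2$ carries a Haefliger structure, because $B\overline\Gamma_2$ is $3$-connected \cite{Th2}. This gives (ii).
\end{proof}

\begin{theorem}\label{thm:total}
If $L$ is a closed stably parallelizable manifold, then $L\times S^1$ has a total foliation, and hence local product structures of every type.
\end{theorem}

\begin{remark}
A total foliation is orthogonal for metrics of the local form $\sum e^{2f_i}dx_i^2$, the analogue with $n$ factors of the normal form of a conformal product. We do not know whether every closed parallelizable manifold of dimension at least four has a total foliation.
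\end{remark}

An \emph{elementary modification} of a splitting replaces one distribution $H_j$ by another complement of $E_j$, and keeps the other $H_i$. The complements of $E_j$ form an affine space, so \emph{elementary modifications do not change the homotopy class of the splitting}.

Let $B$ be a manifold without boundary. A \emph{connection} over a manifold $N$, with fibre $B$, is a $1$-form $\A$ on $N$ whose values are vector fields supported in a fixed compact subset of $B$. We identify it with the distribution $\{w+\A(w):w\in TN\}$ on $B\times N$, and call it \emph{flat} if this distribution is integrable. Let $\G(B)$ be the group of compactly supported isotopies of $B$ starting at the identity, modulo homotopy with fixed ends. A connection over the circle defines such an isotopy, whose class in $\G(B)$ is its \emph{monodromy}. Connections over several circles, vanishing near the base points, can be pulled back by a map to their wedge, and the result is flat.

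\begin{lemma}\label{lem:planar}
Let $D_1,\dots,D_r$ be disjoint closed discs in the interior of a closed disc $D_0$. Suppose that connections over the circles $\partial D_m$ are given, with monodromies $\phi_m$. If $\phi_0$ is a product of conjugates of $\phi_1,\dots,\phi_r$, then they extend to a flat connection over $D_0\setminus\bigcup_{m\geq1}\Int D_m$, pulled back from the boundary on a collar.
\end{lemma}

\begin{proof}
A homotopy $g(s,t)$ with fixed ends between two isotopies gives a flat connection over the annulus, with parallel sections $(s,t)\mapsto g(s,t)(b)$. So we may assume that the isotopy over $\partial D_0$ is the concatenation spelled by the given product. Now pull back from a wedge with one circle for each $\phi_m$, $m\geq1$, and one for each conjugating element.
\end{proof}

We need three facts about the groups $\G(B)$.

\begin{theorem}[Thurston; Burago--Ivanov--Polterovich]\label{thm:groups}
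The group $\G(B)$ is generated by isotopies supported in balls. The group $\G(\R^p)$ is perfect, and each of its elements is a product of two commutators.
\end{theorem}

For the first two assertions, see \cite{Th2} and \cite[Chapter~2]{Ban}. The last follows from \cite[Theorem~2.2(i)]{BIP}: if the subgroups $f^r\Gamma f^{-r}$, $r\geq0$, of a group commute pairwise, then every element of $[\Gamma,\Gamma]$ is a product of two commutators in that group. One takes for $\Gamma$ the image of $\G(B_1)$, where $B_1$ is a bounded ball supporting the given isotopy, and chooses $f$ so that the balls $f^r(B_1)$ are disjoint.

We borrow the following name from \cite{Mei}. Let $D$ be the open unit disc, with angle $\psi$.

\begin{definition}
A \emph{$j$-chart} of a splitting is an open embedding $B\times N\to M$, where $N$ is equipped with a local diffeomorphism to $X_{\hj}$, in which $H_l=\ker dx_l$ for all $l\neq j$.

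It is a \emph{fissure} of type $j$ if $N=\Sigma\times D$ for a closed manifold $\Sigma$, the \emph{core}, and $H_j$ is a connection over $N$ which, outside a compact subset of $N$, is pulled back by $\psi$ from a connection over the circle. The monodromy of the latter is the \emph{monodromy} of the fissure.

A splitting is \emph{fissured} if it has finitely many disjoint fissures such that each $H_j$ is integrable outside a compact subset of the fissures of type $j$.
\end{definition}

A connection pulled back by $\psi$ is not defined over $\Sigma\times\{0\}$. We always multiply it by a function vanishing near this set, without further mention.

Finally we recall \cite[Theorem~A]{Mei}, for the Haefliger structure defined by a map. The description of the exceptional set is taken from \cite[\S1.1]{Mei}.

\begin{theorem}[Meigniez]\label{thm:Mei}
Let $\F$ be a foliation of dimension $p\geq2$ and codimension at least two on a compact manifold $Q$. Let $g:Q\to\R^p$ be a map and let $\omega$ be an $\R^p$-valued $1$-form, injective on $T\F$ and equal to $dg$ near $\partial Q$. Then there is a foliation $\mathcal G$ of codimension $p$, tangent to $\ker dg$ near $\partial Q$, which is complementary to $\F$ outside finitely many disjoint sets of the form
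\[
\Sigma\times D^2\times D^{p-1}\times S^1,
\]
with $\Sigma$ a product of two spheres. In such a set, let $(r,\psi)$ be polar coordinates on $D^2$ and let $(z,\theta)\in D^{p-1}\times S^1$. Then $\F$ is tangent to the last two factors, and outside $\{r\leq\frac12,\ |z|\leq\frac12\}$ the foliation $\mathcal G$ is given by
\begin{equation}\label{eq:Mei}
dz=0,\qquad d\theta+m(r,z)\,dr=v(z)\,d\psi.
\end{equation}
Here $v(z)=0$ for $|z|\geq\frac12$, and $m$ vanishes to infinite order at $r=0$.
\end{theorem}

\section{Reduction to small fissures}\label{sec:reduction}

From now until the end of Section~\ref{sec:system}, all $p_i$ are at least two.

\begin{proposition}\label{prop:fissured}
A splitting that satisfies condition \textup{(c)} of Theorem~\ref{thm:main} is homotopic to a fissured one.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to a cube.} Pull the $k$ Haefliger structures back to a neighbourhood $U$ of the zero section of $TM=\bigoplus E_i$. We obtain foliations $\mathcal M_i$ in general position, whose intersection $\mathcal M$ has codimension $n$. Consider pairs $(g,\Phi)$, where $g:M\to U$ is a map and
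\[
\Phi=(\Phi_i):TM\longrightarrow g^*(TU/T\mathcal M)=\bigoplus_i g^*(TU/T\mathcal M_i)
\]
is an isomorphism. Such a pair defines the splitting $H_i=\ker\Phi_i$, which is a local product structure on any open set where $\Phi$ is induced by $dg$. The zero section and the identity define the given splitting.

Transversality to $\mathcal M$ is an open condition, invariant under diffeomorphisms of $M$. Fix a fine triangulation. By Gromov's local h-principle \cite[\S7.2]{EM}, we may deform the pair, moving $g$ arbitrarily little, until $\Phi$ is induced by $dg$ near the $(n-1)$-skeleton. Each $n$-simplex is then mapped into an open set where the $\mathcal M_i$ are defined by the components of a submersion to $X$.

It therefore suffices to treat, relative to the boundary, a cube $I^n$ with a map $f:I^n\to X$ and a fibrewise isomorphism $\Phi:TI^n\to X$ equal to $df$ near $\partial I^n$.

\emph{Step 2: separating the factors.} Write $I^n=I^{n-1}\times[0,1]$, with coordinates $(y,s)$. The parametric Smale--Hirsch theorem \cite{EM} deforms a family of formal immersions of positive codimension to a family of immersions, relative to the set where they are already genuine. Apply it to the maps $f(\cdot,s)$, and extend the homotopy of monomorphisms to one of isomorphisms. We may thus assume that $\Phi=d_yf+\nu\,ds$ for a function $\nu:I^n\to X$. Put
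\[
R(y,s)=\int_0^s(\partial_sf-\nu)(y,s')\,ds'.
\]
It vanishes for $y$ near $\partial I^{n-1}$, and is independent of $s$ near $s=0$ and near $s=1$.

Choose staircase functions $\kappa_i:[0,1]\to[0,1]$, uniformly close to the identity, whose derivatives have pairwise disjoint supports $J_i\subset(0,1)$. Define
\[
g_i(y,s)=f_i(y,s)-R_i(y,s)+R_i(y,\kappa_i(s)),\qquad \Phi'=d_yg+\nu\,ds,
\]
where $g=(g_i)$. Then $\Phi'$ is uniformly close to $\Phi$, and $(g,\Phi')=(f,\Phi)$ near $\partial I^n$. So we may replace $\Phi$ by $\Phi'$. For $s\notin J_i$ we have $\partial_sg_i=\nu_i$, that is, $\Phi_i'=dg_i$. Hence there are pairwise disjoint compact smooth domains $Q_i\subset\Int I^n$ such that $\Phi_i'=dg_i$ outside a compact subset of $\Int Q_i$.

\emph{Step 3: fissures.} On $Q_j$, the distribution $E_j$ is tangent to the fibres of the submersion $(g_l)_{l\neq j}$. Apply Theorem~\ref{thm:Mei} to this foliation, to $g_j$ and to $\Phi_j'$. In each exceptional set, $(g_l)_{l\neq j}$ factors through a local diffeomorphism $\Sigma\times D^2\to X_{\hj}$, so the interior of this set is a $j$-chart.

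Add to $\theta$ a smooth function equal to $-\int_r^1m(r',z)\,dr'$ outside $\{r\leq\frac34,\ |z|\leq\frac34\}$. Outside this compact set, \eqref{eq:Mei} becomes the connection $d\psi\otimes v(z)\partial_\theta$. Replace $H_j$ by this connection in the exceptional sets and by $T\mathcal G$ on the rest of $Q_j$. This is an elementary modification, and doing it for every $j$ gives a fissured splitting.
\end{proof}

We now make the cores small. We do this one circle factor at a time, as Blankinship did for Antoine's necklace \cite{Bla}. The passage from spheres to tori goes back to Thurston \cite{Th3}.

\begin{lemma}\label{lem:small}
After elementary modifications of the splitting given by Proposition~\ref{prop:fissured}, all fissures lie in finitely many disjoint charts of the following kind. The chart is a $j$-chart $B^+\times N^+$, where $B^+$ is an open ball, and in it $H_j$ is a connection supported in a smaller concentric ball $B$. The fissures in it are sets $B\times N_a$ of type $j$. The closures $\overline{N_a}$ are disjoint, and each is a compact subset of an open set $\Omega_a\subset N^+$ which is mapped diffeomorphically onto an open cube of $X_{\hj}$.
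\end{lemma}

\begin{proof}
Consider one fissure. We treat the components of its core separately. If the core is $S^d\times\Sigma'$ with $d\geq2$, embed the torus $T^d$ in $S^d\times(-\frac12,\frac12)\cong\R^{d+1}\setminus\{0\}$ so that it separates the two ends. It is then the regular zero set of a map $q:S^d\times D\to\R^2$ equal to the second projection outside a compact set. Pulling back by $\arg q$ instead of $\psi$ gives a fissure with core $T^d\times\Sigma'$. So we may assume that the core is a torus.

By Theorem~\ref{thm:groups} and Lemma~\ref{lem:planar}, we may replace the fissure by finitely many parallel ones, each with a ball as fibre. These are the charts $B^+\times N^+$, with $N^+=T^d\times D$.

Recall that the Bing double of an unknotted solid torus $V=S^1\times D^2\subset S^3$ consists of two solid tori in $V$ whose cores, together with a meridian of $V$, form the Borromean rings. Iterating $r$ times gives solid tori $V_1,\dots,V_{2^r}$ which form a trivial link. The group of this link is free on their meridians. In it, the longitudes of $V$ and of the $V_a$ are trivial, and the meridian of $V$ is the iterated commutator $w_r$. Here $w_1=[a,b]$, and $w_{r+1}$ is the commutator of two copies of $w_r$ in disjoint sets of letters. Hence there is a map from $V\setminus\bigcup\Int V_a$ to a wedge of $2^r$ circles which is $w_r\circ\psi$ on $\partial V$, and which on $\partial V_a$ is the meridional angle, with values in the $a$-th circle. Bing \cite{Bing} showed that, for any $\eta>0$ and $r$ large enough, an isotopy of $V$ fixed near $\partial V$ makes every $V_a$ have diameter less than $\eta$. Fix such an $r$.

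Since $\G(B^+)$ is perfect, the monodromy is a product of values of $w_r$. By Lemma~\ref{lem:planar}, we split the fissure into parallel ones, over small subdiscs $D'\subset D$, each having a value of $w_r$ as monodromy. Identify the product of the first circle of $T^d$ and $D'$ with $V$, and pull back by the above map. This replaces the fissure by $2^r$ fissures over the sets $V_a\times T^{d-1}$. Their cores are again tori, and they have small projections to $D$ and to the first circle.

Repeat this inside each new fissure, using its own disc factor and the second of the original circles, and so on. After $d$ steps, the bases $N_a$ of all fissures have arbitrarily small diameter, and lie over a fixed compact subset of $D$. So each lies in a set $\Omega_a$ as required. The final connection has compact support in $B^+$, which gives $B$.
\end{proof}

\section{Filling a fissure}\label{sec:filling}

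For $\delta>0$, consider on a Euclidean space with coordinates $y_a$ the vector field
\[
Z=\sum_a\sin(2\pi y_a/\delta)\,\partial_{y_a}.
\]
On $X_{\hj}$ it is a sum $\sum_{l\neq j}Z_l$ of commuting fields, where $Z_l$ is the field of the same form on $X_l$. So its flow preserves the product structure. Nevertheless, every compact set has small neighbourhoods whose boundary is transverse to $Z$.

\begin{lemma}\label{lem:barrier}
Let $K$ be a compact subset of an open set $\Omega\subset\R^m$. For all small $\delta$ there is a function $F\geq0$ with compact support in $\Omega$ such that $F\geq1$ near $K$, and $ZF>0$ wherever $0<F<1$.
\end{lemma}

\begin{proof}
Let $\rho$ be an even function with $\rho=1$ on $[0,0.6]$, $\rho'<0$ on $(0.6,0.9)$ and $\rho=0$ on $[0.9,\infty)$. Then $\rho'(s)\sin(2\pi s)\geq0$, strictly where $0<\rho<1$. For $q\in\delta\Z^m$ put
\[
\rho_q(y)=\prod_a\rho\big((y_a-q_a)/\delta\big).
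\]
It follows that
\begin{equation}\label{eq:rho}
Z\rho_q\geq0\quad\text{everywhere},\qquad Z\rho_q>0\quad\text{where }0<\rho_q<1.
\end{equation}
Let $F$ be the sum of the $\rho_q$ over the lattice points within distance $\delta$ of $K$ in the maximum norm. Where $0<F<1$, some summand lies strictly between $0$ and $1$.
\end{proof}

A \emph{belt} of type $j$ consists of the following data:
\begin{itemize}
\item the manifold $A=\R/\Z\times\R^{p_j-1}$, with coordinates $(\theta,z)$, and an open ball $B\subset A$;
\item an open set $N\cong\Sigma\times D$ in $X_{\hj}$, with $\Sigma$ closed;
\item for each $l\neq j$, a closed $1$-form $\beta_l$ on $A$, cohomologous to $d\theta$ and vanishing on $B$.
\end{itemize}

\begin{proposition}\label{prop:fill}
Fix a belt. For every small enough $\delta$ there is $\eps_0>0$ such that the following holds for $0<\eps<\eps_0$. Suppose that a splitting on $A\times N$ satisfies
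\begin{equation}\label{eq:tilt}
H_l=\ker(dx_l-\eps\,\beta_l\otimes Z_l)\qquad(l\neq j),
\end{equation}
and that $H_j$ is a connection supported in $B$ for which $B\times N$ is a fissure, with arbitrary monodromy. Then a compactly supported elementary modification makes $H_j$ integrable.
\end{proposition}

It is essential for Section~\ref{sec:system} that $\delta$ and $\eps_0$ do not depend on the monodromy.

\begin{proof}
\emph{Step 1: choices that depend only on the belt.} Choose a compactly supported field $V=v(z)\partial_\theta$ on $A$, with flow $\tau_s$, and a ball $B_0$, such that
\[
\tau_s(B_0)\subset B\quad(0\leq s\leq1),\qquad \tau_1(B_0)\cap B_0=\emptyset.
\]
Choose four disjoint squares $R_m\cong[-2,2]^2$ in $D$, each with coordinates $(s,t)$. Let $S\subset D$ consist of the eight points $(0,\pm1)$. Fix a map $\sigma:D\setminus S\to\R/\Z$ which vanishes outside small neighbourhoods of the four segments $\{0\}\times[-1,1]$. We require that on each strip $|t|\leq\frac12$ it lifts to a function $\tilde\sigma(s)$ increasing from $0$ to $1$. Put
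\[
N'=\Sigma\times\bigcup_m\big(\Int R_m\cap\{|t|>\tfrac12\}\big).
\]
For small $\delta$, Lemma~\ref{lem:barrier} gives a function $F$ for the pair $\Sigma\times S\subset N'$.

\emph{Step 2: a flat connection over $D\setminus S$.} For an isotopy $a$ supported in $B_0$, let $a'=\tau_1a\tau_1^{-1}$ and $c(a)=a^{-1}a'\in\G(B)$. If $b$ is also supported in $B_0$, then $a'$ commutes with $a$ and $b$. Thus $c(a)^{-1}=c(a^{-1})$, and we have the usual displacement identity
\[
[a,b]=c(a^{-1})\cdot b\,c(a)\,b^{-1}.
\]
The monodromy is conjugate in $\G(B)$ to an isotopy supported in $B_0$. By Theorem~\ref{thm:groups} it is therefore a product of four conjugates of elements $c(a_m)$.

Let $a_{m,t}$, $|t|\leq\frac12$, represent $a_m$, and let it be generated by the fields $Y_t$, which vanish for $|t|$ near $\frac12$. Over $R_m\setminus S$ define
\[
\A=d\sigma\otimes V+dt\otimes(\tau_{\tilde\sigma(s)})_*Y_t,
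\]
where the second term is zero outside the strip. On the strip, this connection has the parallel sections $\tau_{\tilde\sigma(s)}a_{m,t}(\cdot)$. Elsewhere it equals $d\sigma\otimes V$. So it is flat. Along $\partial R_m$ it is supported in $B$, and it runs through $a_m'$ on one side and through $a_m^{-1}$ on the opposite side. Its monodromy there is $c(a_m)$.

By Lemma~\ref{lem:planar}, applied with fibre $B$, it extends to a flat connection $\A$ over $D\setminus S$ which agrees with the given one near $\partial D$. We pull $\A$ back to $\Sigma\times(D\setminus S)$. By construction,
\begin{equation}\label{eq:universal}
\A-d\sigma\otimes V\ \text{ is supported in $B$ and vanishes over }N'.
\end{equation}

\emph{Step 3: Reeb components around $\Sigma\times S$.} By \eqref{eq:tilt}, $E_j$ is the graph over $TA$ of $\eps\sum_l\beta_l\otimes Z_l$. So $E_j\cap\ker dz$ is spanned by
\[
\xi=\partial_\theta+\eps\sum_{l\neq j}\beta_l(\partial_\theta)Z_l.
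\]
Write $d\theta-\beta_l=dh_l$, and define on $A\times N$
\[
\Psi(\theta,z,y)=\exp\Big(\eps\sum_{l\neq j}h_l(\theta,z)Z_l\Big)(y),\qquad \tilde F=F\circ\Psi.
\]
Since the $Z_l$ commute and $\partial_\theta h_l+\beta_l(\partial_\theta)=1$, we have
\begin{equation}\label{eq:xiF}
\xi\tilde F=\eps\,(ZF)\circ\Psi.
\end{equation}

Choose three functions with values in $[0,1]$. The function $\lambda$ equals $1$ on $(-\infty,\frac13]$ and $0$ on $[\frac23,\infty)$. The function $\kappa$ equals $1$ on $[\frac13,\frac23]$ and is supported in $(\frac14,\frac34)$. The function $\mu(z)$ has compact support and equals $1$ on the support of $v$. Put
\[
\chi=1-\mu(z)\kappa(\tilde F),\qquad
\alpha=d\theta-v(z)\lambda(\tilde F)\,d\sigma,\qquad
\omega=\chi\alpha+(1-\chi)\,d\tilde F.
\]
Note that $\omega=d\theta$ where $\mu(z)=0$.

Fix a small neighbourhood $N''$ of $\Sigma\times S$. Choose $\eps_0$ so that, for $\eps<\eps_0$ and $z$ in the support of $\mu$, three conditions hold: $\tilde F$ vanishes outside a fixed compact subset of $N'$; $\tilde F>\frac34$ over $N''$; and $|v\,d\sigma(\xi)|<1$ over $N\setminus N''$. These conditions involve only the belt and the choices just listed, not the monodromy.

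Over $N''$ we have $\omega=d\theta$, so $\omega$ is smooth. Define
\[
H_j'=\ker dz\cap\ker\omega\quad\text{over }N',\qquad H_j'=\A\quad\text{elsewhere}.
\]
Where $\tilde F<\frac14$, the distribution $\ker dz\cap\ker\omega$ is the connection $d\sigma\otimes V$. So the two definitions fit together by \eqref{eq:universal}, and $H_j'=H_j$ outside a compact set.

On a level set of $z$, the functions $\chi$ and $\lambda$ depend only on $\tilde F$, and $\chi v\lambda'=0$. Hence on this level set
\[
d\omega=\chi'\,d\tilde F\wedge\alpha,\qquad \omega\wedge d\omega=0.
\]
Moreover $\alpha(\xi)>0$ by the choice of $\eps_0$, and $\xi\tilde F>0$ wherever $\chi<1$, by \eqref{eq:xiF} and Lemma~\ref{lem:barrier}. Thus $\omega(\xi)>0$. It follows that $\ker dz\cap\ker\omega$ is an integrable complement of $E_j$. By \eqref{eq:universal} it equals $H_j'$, except possibly on $B\times(N\setminus N')$. There $E_j$ is tangent to $B$ and $H_j'$ is a flat connection, so the same conclusion holds.
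\end{proof}

\section{A closed system of fissures}\label{sec:system}

To apply Proposition~\ref{prop:fill} we must create the holonomy \eqref{eq:tilt}. Doing so creates new fissures, which need the same treatment. In this section we arrange that finitely many fissures suffice.

We work in $X$ with its standard splitting. Write $x_m=(u_m,w_m)\in\R\times\R^{p_m-1}$. The line $w_m=0$ is the \emph{axis} of $X_m$, and the maximum norm of $w_m$ is the \emph{height}. The \emph{shadow} of a set is its image under the coordinates $u$. A \emph{cell} in $X_m$ is a set $[a,b]\times[-h,h]^{p_m-1}$ with $a<b$ and $0<h<1$. It is \emph{low} if $h<\frac12$. A \emph{box} is a product of cells, and it is low if all of them are.

\begin{lemma}\label{lem:block}
Let $W\subset X$ be a box, let $j\neq l$, and let $K\subset\Int W_{\hj}$ be a box. Let $\phi_t$ be a compactly supported isotopy of $\Int W_l$. An elementary modification of $H_l$ in $\Int W$ produces a splitting with a single fissure $\Int W_l\times N$, of type $l$, with the following properties.
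\begin{enumerate}[label=\textup{(\roman*)}]
\item The set $N$ does not depend on the isotopy.
\item The leaves of $E_j$ carry $K$ across $W$, along the axis of $W_j$, without meeting $W_l\times\overline N$. The holonomy is $\phi_1$ on the $l$-th factor and the identity on the others.
\item If $\phi_t$ is the flow of a field $Y$, then near these paths $H_l=\ker(dx_l-\beta\otimes Y)$, where $\beta=b(u_j)\,du_j$ is a fixed form with integral one.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma$ be the axis of $W_j$, and put $T=\gamma\times\prod_{m\neq j,l}K_m\subset W_{\hat l}$. In the hyperplane $u_j=\text{const}$ through the midpoint of $\gamma$, choose a smooth closed disc $\Delta\subset\Int W_{\hat l}$ whose interior contains the intersection of this hyperplane with $T$. Let $N$ be a thin tubular neighbourhood of $\partial\Delta$, with closure disjoint from $T$.

The Pontryagin--Thom construction for $\Delta$ gives a map $W_{\hat l}\setminus\partial\Delta\to\R/\Z$ which vanishes near $\partial W_{\hat l}$ and depends only on the angle in $N$. Near $T$ it depends only on $u_j$ and goes once around the circle. Pull back by this map the connection over the circle defined by $\phi_t$.
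\end{proof}

We call $W$ a \emph{block} with \emph{label} $(j,l)$ and \emph{window} $K$. If the isotopy is trivial, the splitting remains standard.

An \emph{arm} of type $j$ is a set $\gamma\times K$, where $\gamma\subset X_j$ is an arc and $K\subset X_{\hj}$ is a box, the \emph{cross-section}. Arms serve to prolong the chart of a fissure along the leaves of $E_j$. Each block $W$ with label $(j,l)$ is given one arm of type $l$. It has cross-section $W_{\hat l}$ and leaves $W$ at an end of the axis of $W_l$. An arm of type $j$ may \emph{cross} this block if its cross-section lies in the window. It then follows the paths of Lemma~\ref{lem:block}(ii), and continues with any box that contains the image of its cross-section.

Crossing a block can shrink an arm in one factor, at the cost of a new arm. The next lemma shows that this process terminates.

\begin{lemma}\label{lem:shrink}
Let $P=\prod P_m\subset\R^k$ be a product of open intervals, and let $C_m\subset P_m$ be open intervals with $C_j=P_j$. Suppose that an arm of type $j$ arrives along the axis at an endpoint of $P_j$, and that nothing built so far has a shadow meeting $P$. Suppose that each cell $K_m$ of its cross-section is either \emph{good}, meaning low with shadow in $C_m$, or \emph{bad}, meaning that its shadow lies in $P_m\setminus\overline{C_m}$.

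Then one can prolong the arm and add finitely many blocks with their arms, all lying over $P$ and running along the axes, so that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item two of these objects have disjoint shadows, unless one is an arm that leaves or crosses the other;
\item every arm ends over $P$, outside the shadows of the blocks, with a cross-section whose cells are low and have shadows in the intervals $C_m$;
\item the final cross-sections of two arms of the same type have disjoint shadows.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the number of bad cells, for all $j$ at once. If there are none, prolong the arm a little and stop.

Let $K_m$ be bad. Place a block $W$ with label $(j,m)$ and window $K$ on the continuation of the arm, over $P$, as follows. The cell $W_j$ is low and short. For $r\neq j,m$, the cell $W_r$ is slightly larger than $K_r$, so it is good or bad as $K_r$ is. The cell $W_m$ contains $K_m$ in its interior, and its shadow has one endpoint $e$ in $C_m$. This point divides $C_m$ into an open interval $C_m'$ inside the shadow of $W_m$ and an open interval $C_m''$ outside it. Choose the isotopy so that, on crossing the block, $K_m$ is carried into a low cell over $C_m'$.

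Choose disjoint open intervals $C_j',C_j''\subset P_j$ such that $C_j''$ contains the shadow of $W_j$ and $C_j'$ lies further along the arm. Let $P'$ be obtained from $P$ by replacing $P_j,P_m$ with $C_j',C_m'$. Define $P''$ in the same way with $C_j'',C_m''$.

The old arm now arrives at $P'$ with one bad cell fewer. The arm of $W$ has type $m$. It leaves $W$ at $u_m=e$ and so arrives at $P''$. Its cell $W_j$ is good, so it also has one bad cell fewer than $K$. The shadows of the block and of the two arms do not meet $P'$ or $P''$. Apply the induction hypothesis in both. The sets $P'$ and $P''$ are disjoint in the $j$-th and in the $m$-th coordinate. Every cross-section involves at least one of these two coordinates, so (iii) holds.
\end{proof}

\begin{lemma}\label{lem:stations}
There is a finite family of blocks, with pairwise disjoint shadows, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
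\item each shadow meets $[0,1]^k$ and has sides shorter than one;
\item all cells of the windows have height $\frac12$;
\item for each label $(j,l)$, the interiors of the shadows of the windows with this label cover $[0,1]^{k-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only the shadows need to be chosen, and we treat the labels one at a time. Each segment crossing $[0,1]^k$ in the direction $u_j$ is connected and has length one. So it is not covered by the disjoint closed shadows chosen before. Take a small cube, disjoint from them, centred at a point of the segment. By compactness, finitely many of these cubes suffice for the projections of the concentric open cubes of half the size to cover $[0,1]^{k-1}$. Make the cubes disjoint by replacing their $j$-th sides with short disjoint subintervals of $[0,1]$. The closures of the half-size projections are the shadows of the windows.
\end{proof}

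We call these blocks \emph{stations}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (c), and take the fissured splitting given by Proposition~\ref{prop:fissured} and Lemma~\ref{lem:small}. We work in one of the charts $B^+\times N^+$, of type $i$. For each fissure $B\times N_a$, choose an open ball $U_a$ in $B^+$, so that the closures of these balls and of $B$ are disjoint. Since $p_i\geq2$, there is an arc $\gamma_a$ from $\partial B$ to $\partial U_a$ which otherwise avoids all these closed balls. The sets $U_a\times\Omega_a$ are disjoint, the splitting on them is standard, and each is isomorphic to $X$. We carry out the following construction in each of them.

\emph{Step 1: blocks and arms.} Place the stations of Lemma~\ref{lem:stations} in $X$, for the moment with trivial isotopies. Surround their shadows with pairwise disjoint products $\Pi=\prod\Pi_m$ of open intervals.

For a station $W$, choose open intervals $C_m\subset\Pi_m\cap[0,1]$ whose closures miss the shadows of the $W_m$. This is possible by Lemma~\ref{lem:stations}(i). We take these intervals disjoint for different stations, and so short that a product of $k-1$ of them has diameter less than the Lebesgue numbers of the coverings in Lemma~\ref{lem:stations}(iii). If $W$ has label $(j,l)$, run its arm along the axis of $X_l$ towards $C_l$. Then apply Lemma~\ref{lem:shrink}, with $P_l=C_l$ and $P_m=\Pi_m$ for $m\neq l$.

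Choose one more family of equally short intervals in $[0,1]$, disjoint from the previous ones, and a low box $K^0\subset X_{\hat\imath}$ over them. We choose the isomorphism $U_a\times\Omega_a\cong X$ so that $\overline{N_a}$ lies in $K^0$, and so that $\gamma_a$ is continued by a ray coming from infinity along the positive second coordinate axis of $X_i$. This is the arm of the original fissure.

Every fissure now has an arm. The final cross-sections of arms of the same type are disjoint. The final cross-section of an arm of type $j$ lies, for each $l\neq j$, in the interior of the window of a station with label $(j,l)$.

\emph{Step 2: closing the arms.} Consider an arm of type $j$ with final cross-section $K$, and select one such station for each $l\neq j$. Since $p_j\geq2$, the space $X_j$ contains the half-plane
\[
O=\{(u,t,0,\dots,0):t\geq1\}.
\]
For each selected station $W$, take an arc in $X_j$ which descends from $O$ to the axis just before $W_j$, runs along the axis through $W_j$, and rises to $O$ just after it. We keep its shadow in $\Pi_j$. These arcs have disjoint shadows, because the sets $\Pi$ are disjoint and their projections along $u_j$ all contain the shadow of $K$. Join the arcs within $O$ to form an embedded circle which passes through each of them in the direction of increasing $u_j$. Finally, prolong the arm, with cross-section $K$, by rising from its end to $O$ and continuing in $O$ until it first meets the circle, and add the circle to it. The arm of the original fissure is already in $O$.

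We check that the new pieces create no intersections, apart from the intended crossings of the selected stations.
\begin{itemize}
\item A piece over $O$ has height at least one in $X_j$. The only other objects with this property are pieces of arms of type $j$ with their final cross-sections, and these are disjoint from $K$.
\item The piece that rises from the end of an arm has the same shadow as this end. It lies over one of the sets $P$, and by Lemma~\ref{lem:shrink} its shadow misses those of the other blocks and arms of Step~1.
\item A piece passing through a station $W$ with label $(j,l)$ lies over its set $\Pi$, with $u_l$ in the interior of the shadow of $W_l$. So it misses the arm of $W$ and everything over the sets $P$. The other pieces passing through $W$ have type $j$ and cross-sections disjoint from $K$.
\end{itemize}

For each fissure, we have obtained a compact set in a leaf of $E_j$, made of the closed fibre ball, an arc and a circle. The leaves of $E_j$ carry $\overline N$ along this set, with trivial holonomy around the circle. By the checks above and Lemma~\ref{lem:block}(ii), the compact sets swept out in this way are embedded and pairwise disjoint. A thin regular neighbourhood of the ball, arc and circle is diffeomorphic to $A=\R/\Z\times\R^{p_j-1}$. So the charts of all fissures extend to pairwise disjoint $j$-charts $A\times N$, in each of which $H_j$ is a connection supported in the fibre ball. We identify $N$ with its copy in the final cross-section, and orient $\theta$ along the circle.

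For each $l\neq j$, the form $\beta$ of Lemma~\ref{lem:block}(iii) at the selected station defines a closed form $\beta_l$ on $A$. It has period one and vanishes on the fibre ball. Thus every fissure lies in a belt, and these belts do not depend on the isotopies that we shall put in the stations.

\emph{Step 3: filling.} There are finitely many belts. Choose $\delta$, and then $\eps$, so that Proposition~\ref{prop:fill} applies to all of them. In each station $W$ with label $(j,l)$, replace the trivial isotopy by the flow of a field with compact support in $\Int W_l$ which equals $\eps Z_l$ on the $l$-th cell of the window.

This elementary modification has two effects on the belts. It gives the fissure of $W$ a monodromy, and it produces the distribution $H_l$ of \eqref{eq:tilt} in the belts that cross $W$. Every belt now satisfies the hypotheses of Proposition~\ref{prop:fill}, which allows arbitrary monodromy. Apply the proposition in each belt. The belts are disjoint, so these modifications do not interfere.

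All the $H_j$ are now integrable. Since Proposition~\ref{prop:fissured}, we have made only elementary modifications, so the result is homotopic to the given splitting.
\end{proof}

\section{Factors of rank one}\label{sec:one}

If $p_j=1$, an arm has no room to turn back, and the construction of Section~\ref{sec:system} does not apply. The field $Z$ still gives total foliations when there is a circle factor. The argument is in the spirit of Giroux's convex surfaces in contact topology \cite{Gi}.

\begin{proof}[Proof of Theorem~\ref{thm:total}]
Let $\dim L=n-1$. By Hirsch's immersion theorem there is a local diffeomorphism $\iota:L\times(-1,1)\to\R^n$. We pull back by $\iota$ the coordinate fields $\partial_a$, the field $Z$ and the lattice $\delta\Z^n$. Let $h$ be the projection to $(-1,1)$. All estimates below are made near the compact set $|h|\leq\frac12$. We first find a hypersurface diffeomorphic to $L$ and transverse to $Z$.

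Choose $c>0$ with $\max_a|\partial_ah|>2c$. Let $\kappa$ be an odd smooth function which vanishes on $[0,2c]$ and is positive on $(2c,\infty)$. The field $Y=\sum_a\kappa(\partial_ah)\,\partial_a$ satisfies $Yh>0$.

For small $\delta$, the functions $\rho_q$ from the proof of Lemma~\ref{lem:barrier} are defined on $L\times(-1,1)$ for the lattice points $q$ near this compact set. Put
\[
F=\max\{\rho_q:h(q)\leq0\}.
\]
This function is Lipschitz. It equals $1$ where $h\leq-\frac14$ and $0$ where $h\geq\frac14$. By \eqref{eq:rho}, $ZF$ is bounded below by a positive constant almost everywhere on $\{\frac14\leq F\leq\frac34\}$.

Near a point where $\partial_ah>c$, the lattice points with $h(q)\leq0$ form an initial segment of each lattice line in the direction $\partial_a$. Since $\rho=1$ on $[-\frac12,\frac12]$, the maximum of the $\rho_q$ over such a segment is nonincreasing along $\partial_a$. Hence so is $F$. In the same way, $F$ is nondecreasing along $\partial_a$ where $\partial_ah<-c$.

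Let $F_1$ be a sufficiently fine mollification of $F$ in the flat coordinates. Then $YF_1\leq0$, and $ZF_1$ has a positive lower bound on $\{\frac13\leq F_1\leq\frac23\}$. For small $\eta>0$, the function $F_2=F_1-\eta h$ satisfies $YF_2<0$, and $ZF_2>0$ on $L'=\{F_2=\frac12\}$. Every orbit of $Y$ from $h=-\frac12$ to $h=\frac12$ crosses $L'$ exactly once, transversally. So $L'$ is diffeomorphic to $L$.

Since $L'$ is transverse to $Z$, the map
\[
L'\times\R\longrightarrow\R^n,\qquad (y,t)\longmapsto\exp(tZ)(\iota(y)),
\]
is a local diffeomorphism. Pull back by it the $n$ foliations by coordinate hyperplanes. The translation $t\mapsto t+1$ corresponds to $\exp Z$, which is a product of diffeomorphisms of $\R$ and so preserves each of these foliations. They therefore descend to a total foliation of $L'\times\R/\Z\cong L\times S^1$.
\end{proof}

\end{document}
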